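\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\E}[1]{\mathbf{E}\left[#1\right]}
\newcommand{\Prob}[1]{\mathbb{P}\left(#1\right)}
\newcommand{\eps}{\varepsilon}
\newcommand{\sD}{\mathcal D}
\newcommand{\sE}{\mathcal E}
\newcommand{\T}{\mathsf T}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}

\title[The minimal cost of building a search tree]{On the minimal cost of building a binary search tree from random keys}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
The path length of a random binary search tree counts the comparisons spent on its construction. We study the least average number of comparisons with which any search tree on $n$ random keys can be built or, equivalently, with which the keys can be sorted. We prove that this number is $\log_2 n!+O(n^{1/2+\eps})$ for every $\eps>0$, improving the error term $o(n)$ due to Sergeev. The proof uses knockout tournaments and exactly fair comparisons to confine each key to a random interval. These intervals are distributed in such a way that almost every key can be inserted at a moment when its number of possible positions is close to a power of two.
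\end{abstract}
\maketitle

\section{Introduction}

A binary search tree on $n$ distinct keys determines their order. Conversely, sorted keys can be arranged in a search tree of any shape without further comparisons. Measured in comparisons, building a search tree and sorting are therefore the same problem.

In the random permutation model, the usual construction by successive insertions has a cost equal to the path length of the resulting tree. This quantity is well understood, and Aguech, Amri and Sulzbach \cite{aas} have extended its analysis to weighted depths and weighted path lengths. On average, it exceeds the entropy $\log_2 n!$ of the input by about $39$ percent. How closely the best construction approaches the entropy is one of the oldest questions in the analysis of algorithms, see Knuth \cite[Section 5.3.1]{knuth}. As late as 2017, Iwama and Teruyama \cite{it} reported wide agreement that a loss linear in $n$ could not be avoided. Sergeev \cite{sergeev} disproved this by reducing the loss to $o(n)$.

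In this paper we show that the average loss is at most $n^{1/2+o(1)}$. The paper is self-contained apart from three classical estimates stated in Section \ref{sec:tools}.

\section{Preliminaries}

We write $\log$ for the natural and $\lg$ for the binary logarithm, and $|R|$ for the length of an interval $R$. The letter $C$ denotes constants which may change from line to line and may depend on fixed exponents such as $\eps$. An event depending on $N$ has \emph{overwhelming probability} if its complement has probability $O(N^{-a})$ for every $a$.

Let $A(n)$ be the minimum, over all comparison trees sorting $n$ distinct keys, of the average number of comparisons taken over the $n!$ input orders. Only comparisons between keys are counted. Kraft's inequality gives $A(n)\ge \lg n!=n\lg n-1.4426\ldots n+O(\log n)$.

\subsection{Path length and sorting}
The path length $P_n$ of a random binary search tree has mean $2n\log n+O(n)$, see \cite{knuth}. The limit law of $(P_n-\E{P_n})/n$ is due to R\'egnier \cite{regnier} and R\"osler \cite{roesler}. Binary insertion already sorts with $\lg n!+O(n)$ comparisons. For the merge insertion algorithm of Ford and Johnson \cite{fj}, Edelkamp and Wei{\ss} \cite{ew} proved the average-case bound $n\lg n-1.3999n+O(\log n)$. Iwama and Teruyama \cite{it} improved the constant to $1.4106$ by inserting two keys at a time, an operation studied earlier by Hwang and Lin \cite{hl}. Sergeev \cite{sergeev} inserts large groups of keys together and obtains $\lg n!+o(n)$, even in the worst case. We know of no published bound of the form $\lg n!+O(n^{1-c})$ with $c>0$.

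\subsection{The i.i.d.\ model}
As in \cite{aas}, it is convenient to let the keys $U_1,U_2,\ldots$ be independent and uniform on $[0,1]$. Their values are used only in the analysis. An algorithm sees nothing but the outcomes of comparisons.

Suppose that a sorted list grows from $N$ to $2N$ keys. When it holds $\tau$ evenly spread keys, a new key known to lie in an interval $R$ has about $\tau|R|$ possible positions. Binary search wastes nothing if this number is a power of two. We therefore define the \emph{deadline} $D(R)$ as the unique number in $[N,2N)$ for which $\lg(D(R)|R|)$ is an integer. The deadline determines, and is determined by, the \emph{phase} $\lg(1/|R|)\bmod 1$.

\subsection{Three classical estimates}\label{sec:tools}
Hoeffding's inequality \cite{hoeffding} shows that, with overwhelming probability, a sum of at most $N$ independent random variables, each confined to an interval of length $b$, is within $b\sqrt N\log N$ of its mean.

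By the Dvoretzky--Kiefer--Wolfowitz inequality \cite{dkw}, with overwhelming probability, the order statistics of $U_1,\ldots,U_N$ satisfy
\begin{equation}\label{dkw}
\sup_{0<t<1}|U_{(\lceil tN\rceil)}-t|\le\delta:=N^{-1/2}\log N .
\end{equation}

Finally, we need van der Corput's estimate \cite[Theorems 5.9, 5.11 and 5.13]{titchmarsh}. Let $s\ge2$ and $B\ge 1$ be fixed, and let $f$ be real and smooth on $[K/2,K]$ with $\lambda/B\le|f^{(s)}|\le B\lambda$. Then
\begin{equation}\label{vdc}
\frac1K\Big|\sum_{K/2<k\le K}e^{if(k)}\Big|=O\Big(\lambda^{1/(2^s-2)}+K^{-4/2^s}\lambda^{-1/(2^s-2)}\Big).
\end{equation}

\section{Main results}

\subsection{Results in the permutation model}

\begin{theorem}[Minimal average cost]\label{thm:main}
For every $\eps>0$,
\[
\lg n!\le A(n)\le \lg n!+O(n^{1/2+\eps}).
\]
Moreover, there is a randomized algorithm which always sorts correctly and which, on every input of $n$ distinct keys, uses at most $\lg n!+O(n^{1/2+\eps})$ comparisons, both in expectation and with overwhelming probability.
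\end{theorem}

\subsection{Results in the i.i.d.\ model}
Theorem \ref{thm:main} follows by iterating the next result.

\begin{theorem}[Doubling a sorted list]\label{thm:double}
For every $\eps>0$ there is a randomized algorithm which, given the order of $U_1,\ldots,U_N$, sorts $U_1,\ldots,U_{2N}$. It never uses more than $O(N\log^3N)$ comparisons and, with overwhelming probability, it uses at most
\[
\lg\frac{(2N)!}{N!}+N^{1/2+\eps}.
\]
\end{theorem}

The idea is as follows. Suppose that each new key has been confined to an interval $R$ at the cost of $\lg(1/|R|)$ comparisons. Inserting it at its deadline costs a further $\lg(D(R)|R|)$, hence $\lg D(R)$ in total. If the deadlines are evenly spread over $[N,2N)$, these costs add up to about $\lg((2N)!/N!)$. The list itself must also remain evenly spread, so the deadline of a key has to be nearly independent of its value. Bisection alone cannot achieve this, since it never changes a phase. Comparisons among the new keys can.

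\subsection{Further results and remarks}\hfill

\medskip\textbf{Patterns.}
Let $\xi_1,\ldots,\xi_m$ be independent and uniform on $[0,1]$. A \emph{pattern of order $m$} is an almost surely terminating decision tree with the following properties. Its queries have the form $\xi_i<\xi_j$ or $\xi_i<t$ with $t\in(0,1)$. Every query is \emph{fair}, that is, both answers have conditional probability $1/2$. Up to a null set, the inputs leading to any given leaf form a box $J_1\times\cdots\times J_m$. By fairness, the depth of that leaf is exactly
\begin{equation}\label{depth}
\sum_{i=1}^m\lg(1/|J_i|).
\end{equation}
We \emph{mark} one of the variables uniformly at random and denote its interval by $J$.

\medskip\textbf{The refinement process.}
Let $\iota_R$ be the increasing affine map from $[0,1]$ onto $R$. A \emph{refinement process} is a random sequence of intervals $[0,1]=R_0\supset R_1\supset\cdots\supset R_T$ generated as follows. At time $g$, depending on its history $\sigma_g$, which may include auxiliary coin tosses, the process either stops or selects a pattern. In the latter case it runs the pattern on fresh variables and sets $R_{g+1}=\iota_{R_g}(e^ZJ)$. Here $Z\in[-1/N,0]$ is an independent perturbation whose law depends only on the pattern. The following proposition is the core of the paper.

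\begin{proposition}[Uniform deadlines]\label{prop}
Let $0<\eps\le1/10$, $\kappa=1-2\eps$ and $Q=N^{\eps^2}$. For all large $N$ there is a refinement process with the following properties.
\begin{enumerate}
\item[i)] It uses three patterns only. Each has order at most $Q$ and satisfies $|J|\le3/4$ and $\E{|J|^{-(1-\eps)}}\le Q$.
\item[ii)] For every history,
\[
w(\sigma_g):=\E{\sum_{i=g}^T\Big(\frac{|R_g|}{|R_i|}\Big)^{\kappa}\,\Big|\,\sigma_g}\le Q .
\]
\item[iii)] If $\xi$ is a uniform point of $R_T$, then, uniformly in $x\in[0,1]$ and $\tau\in[N,2N]$,
\[
\Prob{\xi\le x,\ D(R_T)\le\tau}=x\,\frac{\tau-N}{N}+O(1/N).
\]
\end{enumerate}
\end{proposition}

\textbf{Earlier ideas.}
Timing insertions so that the number of positions is a power of two is the principle behind \cite{fj}. Comparing two keys and then searching for them with adjusted pivots appears in \cite{hl,it}, and amortizing the rounding loss over many keys is due to Sergeev \cite{sergeev}. Building many copies of one partial order goes back to Sch\"onhage, Paterson and Pippenger \cite{spp}. Step 4 in Section \ref{sec:ref} is a local stopping rule in the spirit of Lov\'asz and Winkler \cite{lw}.

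\medskip\textbf{The exponent $1/2$.}
We do not claim that the exponent is optimal, and we prove no lower bound beyond $\lg n!$. Two steps of our proof each lose about $\sqrt N$: forming groups of keys with nearly equal intervals, and fixing the order of insertion in advance. Theorem \ref{thm:main} says nothing about the worst case of deterministic algorithms.

\medskip\textbf{Outline.}
Section \ref{sec:tour} constructs a pattern whose marked interval is, apart from a rare event, a smooth random dilation of a fixed interval. Section \ref{sec:ref} uses it to prove Proposition \ref{prop}. Section \ref{sec:alg} imitates the refinement process with finitely many keys and proves both theorems.

\section{Proofs}

\subsection{Tournament patterns}\label{sec:tour}
We first show how to separate two variables that have been compared.

\begin{lemma}\label{lem:sep}
Let $0<\alpha<\beta\le2\alpha$ and let $(y,z)$ be uniform on $\{0<y<z,\ \alpha<z<\beta\}$. There is a scale-invariant rule which uses only fair queries $y<t$ and $z<t$ and almost surely ends with a rectangle $J_y\times J_z$. Its first query is $y<(\alpha+\beta)/4$, and a positive answer ends the rule. For $0<a<1$,
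\[
\E{(\beta/|J_y|)^a}\le C,\qquad \E{((\beta-\alpha)/|J_z|)^a}\le1+C(\beta/\alpha-1).
\]
\end{lemma}

\begin{proof}
At every stage the set of possible points is $([y_0,y_1]\times[z_0,z_1])\cap\{y<z\}$. We take the smallest such box, so that $y_0\le z_0$ and $y_1\le z_1$. If $y_1\le z_0$, we stop. Otherwise let $x$ be the length of a longest side, and compare the corresponding variable with its conditional median $t$. The first query is as stated, and $(\alpha+\beta)/4\le\alpha$.

Whenever a query is made, the two sides overlap, so $z-y\le2x$. The set fills at least half of its box. Hence the queried variable has density at most $2/x$, and both parts of its side have length at least $x/4$. If $y$ is queried, the other side is either unchanged or becomes $[t,z_1]\supseteq[t,y_1]$. If $z$ is queried, the other side is either unchanged or becomes $[y_0,t]\supseteq[z_0,t]$. Thus, any side that changes has new length at least $(z-y)/8$. Since each query halves the area, the rule terminates.

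It follows that $|J_y|\ge(z-y)/8$ and $|J_z|\ge\min(\beta-\alpha,(z-y)/8)$. The density of $z-y$ is at most $1/\alpha$, and integration gives both bounds.
\end{proof}

Let $m=2^h$ and $K\ge2$ be powers of two. The pattern $\T(m,K)$ begins with a knockout tournament for the maximum of $\xi_1,\ldots,\xi_m$. These comparisons are fair by symmetry. The pattern then takes the tournament apart from the top.

A \emph{block} of order $M$ with range $[p,q]$ is a subtournament of $M$ variables, distributed as independent uniform variables conditioned on the results within the subtournament and on their maximum lying in $[p,q]$. The $M$th power of the maximum is then uniform on $[p^M,q^M]$. The block is \emph{open} if $p=0$. Initially there is one block, with range $[0,1]$. We maintain that the blocks are conditionally independent, and that $(q/p)^M\le4$ for every block which is not open.

\begin{itemize}
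\item[(a)] In an open block, compare the maximum $\lg K$ times with its conditional median. The range becomes
\[
\big[q((k-1)/K)^{1/M},\ q(k/K)^{1/M}\big],
\]
where the \emph{index} $k$ is uniform on $\{1,\ldots,K\}$. If $k=1$, the block is still open and we repeat.
\item[(b)] A block of order $M\ge2$ which is not open consists of a losing and a winning half. The $(M/2)$th powers of their maxima form a pair $(y,z)$ as in Lemma \ref{lem:sep}, with $\alpha=p^{M/2}$ and $\beta=q^{M/2}$. Apply the rule of that lemma. This \emph{splits} the block into two independent blocks.
\end{itemize}
In (b), the losing half is open with probability $1/2$. Otherwise $J_y\subset[(\alpha+\beta)/4,\beta]$, an interval whose endpoints have ratio at most $8/3$. So the invariant is preserved.

We stop when all blocks have order one and none is open. This defines a pattern. The endpoints of each final interval have ratio at most $4$, and in particular $|J|\le3/4$. The marked variable can be generated from the top by independent fair coins, which choose the winning or the losing half in each split.

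The point of the next bound is that it does not depend on $m$.

\begin{lemma}\label{lem:mom}
For $0<a<1$, the pattern $\T(m,K)$ satisfies $\E{|J|^{-a}}\le CK$, where $C$ depends only on $a$.
\end{lemma}

\begin{proof}
Condition on the event that the marked variable wins exactly $j$ matches. It has probability at most $2^{-j}$. Put $M=2^j$. For $j<h$, let $q_0$ be the right endpoint of the range of the marked block of order $2M$ at the time it is split. For $j=h$, let $q_0=1$. The variable $q_0$ is independent of the conditioning and is at least as large as the marked variable. Hence $\E{q_0^{-a}}\le1/(1-a)$.

Consider the range of the marked block of order $M$ as soon as it is not open, and let $\lambda$ be the length of its image under $x\mapsto(x/q_0)^M$. Rule (a) is applied $i\ge1$ times to this block with probability at most $K^{1-i}$. By Lemma \ref{lem:sep},
\[
\E{\lambda^{-a}\mid q_0}\le C\Big(1+\sum_{i\ge1}K^{1-i}K^{ia}\Big)\le CK .
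\]
The range itself has length at least $q_0\lambda/M$.

In the remaining $j$ splits the marked variable is in the winning half. In the $i$th of them $\beta/\alpha\le4^{2^{-i}}$, and the power map in (b) distorts ratios of lengths within the range by a factor of at most $\beta/\alpha$. By Lemma \ref{lem:sep}, these splits multiply the moment by at most $\prod_{i\ge1}4^{2^{-i}}(1+C2^{-i})\le C$. Altogether,
$\E{|J|^{-a}}\le CK\sum_{j\ge0}2^{-j}2^{ja}\le CK$.
\end{proof}

For tournament patterns we use the perturbation $Z=-Z_0/N$, where $Z_0$ has a fixed $C^\infty$ density supported in $[0,1]$.

\begin{lemma}\label{lem:smooth}
There is an absolute constant $c>0$ such that the following holds for every fixed $\gamma>0$, all large $N$ and $N^\gamma\le K\le m\le N$. For $\T(m,K)$ one can write $e^ZJ=e^XJ^0$, where the interval $J^0$ is determined by a discrete random variable $\sD$, and declare certain values of $\sD$ \emph{regular}, such that:
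\begin{enumerate}
\item[i)] $\sD$ is regular with probability at least $1-m^{-c}$;
\item[ii)] given a regular value of $\sD$, $X$ has a $C^1$ density $f$ with $\int|f'|\le m^4$;
\item[iii)] given that $\sD$ is regular, the law $\mu$ of the phase of $e^ZJ$ has Fourier coefficients $|\hat\mu(l)|\le(2|l|)^{-c}$ for $l\ne0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Call an odd number $v<h$ \emph{good} if three things happen:
\begin{itemize}
\item the marked block of order $2^v$ arises as an open losing half;
\item its first index $k_v$ under rule (a) exceeds $K/2$;
\item the marked block of order $2^{v-1}$ again arises as an open losing half.
\end{itemize}
Distinct odd $v$ involve distinct splits. They are therefore good independently, each with probability $\frac14\cdot\frac12\cdot\frac14=\frac1{32}$.

Let $v$ be good, and let $[0,q]$ and $[0,q']$ be the initial ranges of the two open blocks. By the form of the first query in Lemma \ref{lem:sep},
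\[
q'=q\Big(\frac{\sqrt{k_v-1}+\sqrt{k_v}}{4\sqrt K}\Big)^{2^{1-v}}.
\]
What happens to an open block with range $[0,q']$ is the dilation by $q'$ of what happens to one with range $[0,1]$. So $k_v$ affects the marked interval only through this factor.

Let $\sD$ record the set of good numbers and all coins and answers concerning marked blocks, except for the indices $k_v$ at good $v$. Given $\sD$, these indices are independent and uniform on $(K/2,K]\cap\mathbb Z$. The representation holds with
\[
X=Z+\sum_{v\text{ good}}2^{1-v}\psi(k_v),\qquad\psi(x)=\log(\sqrt{x-1}+\sqrt x).
\]
Call $\sD$ regular if at least $h/100$ numbers are good. Chernoff's bound gives i).

Put $\phi(t)=\frac2K\sum_{K/2<k\le K}e^{it\psi(k)}$. Since $\psi'(x)=1/(2\sqrt{x(x-1)})$, the derivative $|\psi^{(s)}|$ is of exact order $K^{-s}$ on $[K/2,K]$. For $K^{1/2}\le|t|\le N^2$ choose $s\ge2$ with $K^{-3/2}\le|t|K^{-s}<K^{-1/2}$. This $s$ is bounded in terms of $\gamma$, and \eqref{vdc} gives $c'=c'(\gamma)>0$ with
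\begin{equation}\label{phi}
|\phi(t)|\le K^{-c'},\qquad K^{1/2}\le|t|\le N^2 .
\end{equation}
For $|t|\le K^{1/2}$, comparison with an integral gives
\[
|\phi(t)|=\Big|2\int_{1/2}^1x^{it/2}\,dx\Big|+O(K^{-1/2}).
\]
The first term is continuous in $t$, is less than one for $t\ne0$, and tends to zero at infinity. Hence there is an absolute $\rho<1$ with $|\phi(t)|\le\rho$ for $1\le|t|\le N^2$.

Fix a regular value of $\sD$. We claim that
\begin{equation}\label{cf}
\big|\E{e^{itX}\mid\sD}\big|\le|t|^{-5},\qquad|t|\ge m^2 .
\end{equation}
For $|t|\le N^2$, estimate \eqref{phi} applies to every factor $\phi(2^{1-v}t)$. As $h\to\infty$, their product is at most $K^{-c'h/100}\le N^{-10}$. For $|t|>N^2$, use $\E{e^{itZ}}=O((N/|t|)^{12})$. This proves \eqref{cf}. By Fourier inversion, $X$ has a $C^1$ density with $|f'|\le m^4$. Its support lies in an interval of length $\frac43(\psi(K)-\psi(K/2))+1/N<1$. This proves ii).

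Finally, let $t=2\pi l/\log2$, so that $|t|\ge9|l|$. If $|t|\ge m^2$, then iii) follows from \eqref{cf}. Otherwise let $n_t$ be the number of odd $v<h$ with $2^{v-1}\le|t|$. It is at least an absolute positive multiple of $\log|t|$. Each such $v$ which is good contributes a factor of modulus at most $\rho$. Thus, for an absolute $c>0$,
\[
\Prob{\sD\text{ regular}}\,|\hat\mu(l)|\le\Big(1-\frac{1-\rho}{32}\Big)^{n_t}\le(9|l|)^{-c}.
\]
Together with i), this gives iii).
\end{proof}

\subsection{The refinement process}\label{sec:ref}
We prove Proposition \ref{prop}. The process consists of \emph{attempts}. It stops at the first successful attempt. A failed attempt ends at once, and a new one starts from the current interval.

Let $K$ be the power of two in $[N^\gamma,2N^\gamma)$. We use parameters
\[
m_1=K^{a_1},\qquad W=K^{-a_2},\qquad 2^j=K^{a_3},\qquad m_2=K^{a_4}.
\]
The even integers $a_1,\ldots,a_4$ will be chosen in this order, each sufficiently large in terms of $\eps$ and its predecessors. After that, $\gamma$ is chosen small.

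By Lemma \ref{lem:smooth} iii), there is an absolute integer $r$ with $\sum_{l\ne0}|\hat\mu(l)|^r\le0.01$. For $\T(m_2,K)$, the convolution power $\mu^{*r}$ therefore has a density $\omega$ on $\mathbb R/\mathbb Z$ with
\begin{equation}\label{omega}
\|\omega-1\|_\infty\le0.01 .
\end{equation}

\subsubsection{One attempt}
We condition on the past and rescale the starting interval to $[0,1]$. Phases always refer to the lengths before rescaling.

\medskip\textbf{Step 1: two dilations.}
Apply $\T(m_1,K)$ twice, and fail if an outcome is not regular. In the notation of Lemma \ref{lem:smooth}, the resulting interval is
\[
u+e^{Y}|J^0_1|J^0_2,\qquad u=e^{X_1}\min J_1^0,\qquad Y=X_1+X_2 .
\]
Given $(\sD_1,\sD_2,Y)$, it is the translate by $u$ of a fixed interval.

\medskip\textbf{Step 2: a uniform translation.}
Let $\varphi$ be the density of $u$ given $(\sD_1,\sD_2,Y)$. Divide $[0,1]$ into windows of length $W$. Continue with probability $\inf\varphi/\varphi(u)$, the infimum being taken over the window containing $u$, and fail otherwise. Given that we continue, and given the window and $(\sD_1,\sD_2,Y)$, the variable $u$ is uniform on the window.

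To bound the failure probability, let $f$ be the conditional density of $\log u$. It is a translate of the density proportional to $f_1(x)f_2(Y-x)$, where $f_i$ is the density of $X_i$ given $\sD_i$. Averaging over $Y$ gives $\E{\int|f'|}\le\int|f_1'|+\int|f_2'|\le2m_1^4$. Since $\varphi(u)=f(\log u)/u$,
\[
\int_{\sqrt W}^1|\varphi'|\le W^{-1/2}\Big(1+\int|f'|\Big).
\]
A window loses mass at most $W$ times the variation of $\varphi$ on it. Moreover, $u$ is at least one fifth of the marked variable of the first pattern, so $\Prob{u\le\sqrt W}\le5\sqrt W$. Hence Step 2 fails with probability at most $Cm_1^4\sqrt W$.

\medskip\textbf{Step 3: bisection.}
Apply the pattern of order one which bisects $j$ times, with $Z=0$. Let $\sE$ consist of $\sD_1,\sD_2,Y$, the window and these $j$ answers. Given $\sE$, the current interval has a fixed length $\ell\le2^{-j}$, and its left endpoint is uniform on a fixed interval $[v_0,v_0+W]$.

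\medskip\textbf{Step 4: the phase.}
Let $\nu$ be the density of the phase which corresponds to a uniform deadline. It is a rotation of $2^x\log2$, $0\le x<1$, so $0.69\le\nu\le1.39$.

Apply $\T(m_2,K)$ $r$ times, and fail if an outcome is not regular. Given no failure, the phase has a density $\omega_0$ which is a rotation of $\omega$. The function $\omega_0-\nu$ has mean zero and modulus at most $0.4$. By \eqref{omega}, the function
\[
b=\frac12+\sum_{i\ge0}(\omega-1)^{*i}*(\omega_0-\nu)
\]
satisfies $0.09\le b\le0.91\le\omega_0$ and $b-\omega*b=\omega_0-\nu$.

If the current phase is $\theta$, then, with probability $b(\theta)/\omega_0(\theta)$, apply $\T(m_2,K)$ another $r$ times, again failing if an outcome is not regular. With the remaining probability apply no pattern, but toss a coin and fail with the same probability as in the first case. Given $\sE$ and no failure, the phase now has density
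\[
\omega_0-b+\omega*b=\nu .
\]
Step 4 fails with probability at most $Cm_2^{-c}$.

Given $\sE$, none of these decisions depends on $u$. Write the current interval as $[v,v+\lambda]$. Given $\sE$ and all outcomes of Step 4, the length $\lambda\le\ell$ is fixed, and $v$ is uniform on an interval of length $W$ which contains $[v_0+\ell,v_0+W]$.

\medskip\textbf{Step 5: the edges of the window.}
Position and phase are now independent except near the edges of the window. We remove this dependence by one more rejection.

Put $L=K2^{-j}$, so that $4L<W$. Fix a $C^\infty$ probability density $\zeta$ supported in $[0,1]$. Let $\chi$ be the compactly supported function with
\[
\chi'(x)=\frac1L\zeta\Big(\frac{x-v_0-L}{L}\Big)-\frac1L\zeta\Big(\frac{x-v_0-W+2L}{L}\Big).
\]
It vanishes outside $[v_0+L,v_0+W-L]$ and equals one on $[v_0+2L,v_0+W-2L]$. Set $B^*(v)=\lambda\sum_{i\ge0}\chi'(v-i\lambda)$. By telescoping,
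\[
\frac1\lambda\int_{x-\lambda}^xB^*(v)\,dv=\chi(x).
\]
By Poisson summation, for every fixed $s$ and uniformly in $x$,
\[
\frac\lambda L\sum_{i\in\mathbb Z}\zeta\Big(x+\frac{i\lambda}{L}\Big)=1+O((\lambda/L)^s).
\]
Since $\lambda/L\le N^{-\gamma}$, the error is $O(1/N)$. Consequently $B^*$ is uniformly within $O(1/N)$ of a function $B$ with values in $[0,1]$ and support in $[v_0+L,v_0+W-L]$. Declare the attempt successful with probability $B(v)$, and fail otherwise.

Condition on $\sE$ and on the outcomes of Step 4. On the event of success, a uniform point $\xi$ of the final interval has the subprobability density $(\chi(x)+O(1/N))/W$ on $[v_0,v_0+W]$. This has two consequences. First, the conditional probability of failure in Step 5 is at most $CL/W$. Second, as $\chi$ depends on $\sE$ only, we obtain the following observation.

\begin{itemize}
\item[\textbf{O}:] Restricted to the event of success, the joint law of $\xi$ and the deadline is within $O(1/N)$, in total variation, of the product of a subprobability measure and the uniform law on $[N,2N)$.
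\end{itemize}

\subsubsection{Repeated attempts}
Let $F\ge1$ be the total factor by which the tournament patterns of an attempt shrink the interval. There are at most $2r+2$ of them, so Lemma \ref{lem:mom} gives $\E{F^{1-\eps}}\le K^{2r+3}$ for large $N$. By H\"older's inequality, $\E{F^\kappa\mathbf 1_H}\le K^{2r+3}\Prob{H}^\eps$ for every event $H$.

The whole attempt shrinks the interval by the factor $S=F$ if it fails in Step 1 or 2, and by $S=2^jF$ otherwise. We use H\"older's inequality for Steps 1, 2 and 4, and the conditional bound for Step 5. This gives
\[
\E{S^\kappa\mathbf 1_{\text{failure}}}\le CK^{2r+3}\Big(m_1^{-c\eps}+(m_1^4\sqrt W)^\eps+\frac{K2^{-2\eps j}}{W}+2^jm_2^{-c\eps}\Big).
\]
Choose $a_1,\ldots,a_4$ successively so that each of the four terms in brackets is at most $K^{-2r-4}$. For large $N$,
\begin{equation}\label{contr}
\E{S^\kappa\mathbf 1_{\text{failure}}}\le1/2 .
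\end{equation}
In particular, the expected number of attempts is at most two.

An attempt applies at most $2r+3$ patterns. Given any history, the shrinking factor of the next pattern has $\kappa$th moment at most $K^C$, where $C$ does not depend on $\gamma$. So the remainder of the current attempt contributes at most $K^C$ to $w(\sigma_g)$. By \eqref{contr}, the $i$th later attempt contributes at most $2^{-i}K^C$. Choosing $\gamma$ small, we obtain i) and ii).

Summing \textbf{O} over the attempts shows that the law of $(\xi,D(R_T))$ is within $O(1/N)$ of the product of its first marginal and the uniform law. To identify this marginal, start with a uniform point $\xi^{(0)}\in[0,1]$. At time $g$, use $\iota_{R_g}^{-1}(\xi^{(g)})$ as the marked variable and set $\xi^{(g+1)}=\iota_{R_g}(e^Z\iota_{R_g}^{-1}(\xi^{(g)}))$. By induction, $\xi^{(g)}$ is uniform on $R_g$ given $\sigma_g$. Moreover, $|\xi^{(T)}-\xi^{(0)}|\le\sum_g|R_g|/N\le4/N$. This proves iii). \qed

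\subsection{The sorting algorithm}\label{sec:alg}
We prove Theorem \ref{thm:double}. Fix $\eps,\kappa,Q$ as in Proposition \ref{prop} and let $N$ be large. We write $x\lesssim y$ if $x=O(N^{a\eps}y)$ for an absolute constant $a$. As $\eps$ is arbitrary, it suffices to show that the excess cost is $\lesssim\sqrt N$. We condition on the values of the \emph{old} keys $U_1,\ldots,U_N$ and assume \eqref{dkw}.

\subsubsection{Preparing the keys}
Each new key $e$ carries a history $\sigma_e$ of the refinement process, with current interval $R_e$, and a \emph{tolerance} $d_e$. Initially $R_e=[0,1]$ and $d_e=\delta$. Put $\rho_e=d_e/|R_e|$. A key may be \emph{set aside}. A key that has not been set aside is \emph{finished} if its process has stopped, and \emph{active} otherwise. As long as there are active keys, we perform the following round.

\medskip\textbf{Grouping.}
Divide the active keys into classes according to their next pattern, the number $s\in\{1,1/2,1/4,\ldots\}$ with $s/2<|R_e|\le s$, and the integer $\lfloor\min R_e/s\rfloor$. In a class of $p$ keys, the points $(\min R_e,\max R_e)$ lie in a square of side $2s$. Sweeping $\lceil\sqrt p\,\rceil$ strips in turn gives a path of length $O(s\sqrt p)$ through these points, as in Few \cite{few}. Cut the path into consecutive groups whose size $m$ is the order of the pattern. Set aside the fewer than $m$ keys that remain. Let $\Lambda_G$ be the diameter of the points of a group $G$. Within the class,
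\begin{equation}\label{path}
\sum_G\Lambda_G\le Cs\sqrt p .
\end{equation}

\textbf{Running the patterns.}
For each group $G$, let $I$ be the interval $R_e$ of its first member. Assign the members to the variables of the pattern in uniformly random order. Answer a query $\xi_i<\xi_j$ by comparing the two keys. Answer a query $\xi_i<t$ by comparing the key with the old key of rank $\lceil N\iota_I(t)\rceil$. If no leaf is reached within $m\lg^2N$ comparisons, set the whole group aside.

\medskip\textbf{Updating.}
Otherwise each member $e$ regards itself as the marked variable. It extends $\sigma_e$ by the leaf reached and by its own perturbation and coins. Thus $R_e$ becomes $\iota_{R_e}(e^ZJ)$. Increase $d_e$ by $\Lambda_G+1/N$, and set $e$ aside if now $\rho_e>\rho_*:=N^{-4\eps}$.

\medskip
Active keys have $|R_e|\ge\delta$. By Proposition \ref{prop} i), there are therefore $O(\log N)$ rounds.

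Let $\hat R_e$ be the interval to which $e$ is confined by its own comparisons with old keys. We claim that, after each round:

\begin{itemize}
\item[\textbf{I}:] Given all answers and coins so far, the keys not set aside are independent and uniform on their intervals $\hat R_e$. Each endpoint of $\hat R_e$ is within $d_e$ of the corresponding endpoint of $R_e$.
\end{itemize}

Indeed, the polytope belonging to a leaf of a pattern is a box. Hence every endpoint of $J_i$ other than $0$ and $1$ is a threshold with which $\xi_i$ was compared, and an answer $\xi_i<\xi_j$ implies $\max J_i\le\min J_j$. Thresholds are replaced by old keys in a monotone way. So, once a leaf is reached, the comparisons within the group are implied by those with old keys. Reaching the leaf is thus a product event, which proves the first assertion. The old key replacing $t$ is within $\delta+\Lambda_G$ of $\iota_{R_e}(t)$, and the perturbation moves endpoints by at most $1/N$. As $d_e\ge\delta$, the second assertion follows by induction.

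\subsubsection{The error of one round}
Consider round $g$ and condition on the past. For $e\in G$ put $\eta_e=(\Lambda_G+1/N)/|R_e|$. Define
\[
\Omega_g=\sum_{e\text{ active}}\rho_e^\kappa,\qquad H_g=N^{2\eps}\sum_G\sum_{e\in G}\eta_e .
\]
Since $\eta_e\ge1/N$, we have $\sum_e\eta_e^\kappa\le H_g$. Since $1/|R_e|\le\rho_e/\delta$, we have $\sum_{e\text{ active}}1/|R_e|\le\Omega_g/\delta$. There are $O(\log N)$ values of $s$, and $O(1/s)$ classes for each of them. By the Cauchy--Schwarz inequality,
\[
\sum_{\text{classes}}\sqrt p\le\Big(\sum_{\text{classes}}s\Big)^{1/2}\Big(\sum_{\text{classes}}\frac ps\Big)^{1/2}\le C\big(\sqrt N\,\Omega_g\big)^{1/2}.
\]
With \eqref{path} and $\Omega_g\le N$, this gives
\begin{equation}\label{H}
H_g\le CQN^{2\eps}\big(\sqrt N\,\Omega_g\big)^{1/2}.
\end{equation}

Let $\theta_G$ be the total variation distance between the outcome of group $G$ and the leaf of the pattern run on independent uniform variables. By \textbf{I}, replacing the keys by independent uniform points of $I$ changes their law by at most $C\sum_{e\in G}(\rho_e+\eta_e)$.

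For such points, the old keys give the same answers as the exact thresholds $\iota_I(t)$, unless some point is within $\delta$ of an endpoint of its interval $\iota_I(J_i)$. By \eqref{depth}, this exceptional event also contains the event that the depth exceeds $m\lg^2N$. Its probability is at most
\[
m\,\E{\min\Big(1,\frac{2\delta}{|I||J|}\Big)}\le mQ\Big(\frac{2\delta}{|I|}\Big)^{1-\eps}\le CQ\sum_{e\in G}\rho_e^{1-\eps}.
\]
Since $\rho_e^{1-\eps}\le\rho_*^{\eps}\rho_e^\kappa=Q^{-4}\rho_e^\kappa$, we obtain
\begin{equation}\label{Theta}
\Theta_g:=\sum_G\theta_G\le C\big(Q^{-3}\Omega_g+QH_g\big).
\end{equation}
For each $e\in G$, the law of the new history is within $\theta_G$ of the transition law of the refinement process. Different groups evolve independently.

\subsubsection{The errors of all rounds}
Let $\Phi_g=\sum_e\rho_e^\kappa w(\sigma_e)$, the sum being over the keys not set aside before round $g$. Each term is at most $Q$, and initially $\Phi_0\le NQ\delta^\kappa\lesssim\sqrt N$.

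For a key in a group, the new value of $\rho_e$ is $(\rho_e+\eta_e)|R_e|/|R_e'|$, where primes denote new values. Under the transition law of the refinement process,
\[
\E{(|R_e|/|R'_e|)^\kappa w(\sigma_e')}=w(\sigma_e)-1 .
\]
The new term of $e\in G$ therefore has conditional expectation at most
\[
(\rho_e^\kappa+\eta_e^\kappa)(w(\sigma_e)-1)+Q\theta_G .
\]
A key set aside during the grouping loses its whole term, which is at least $\rho_e^\kappa$. Using \eqref{H}, \eqref{Theta} and the inequality of arithmetic and geometric means, we get
\begin{align*}
\E{\Phi_{g+1}\mid\text{past}}&\le\Phi_g-\Omega_g+QH_g+Q^2\Theta_g\\
&\le\Phi_g-\tfrac12\Omega_g+CQ^8N^{4\eps}\sqrt N .
\end{align*}
Each group contributes at most $Q^2$ to $\Phi_{g+1}$. By Hoeffding's inequality, with overwhelming probability, $\Phi_{g+1}$ exceeds its conditional mean by at most $Q^2\sqrt N\log N$. Summing over the $O(\log N)$ rounds, we find that, with overwhelming probability,
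\begin{equation}\label{sums}
\sum_g(\Omega_g+H_g+\Theta_g)\lesssim\sqrt N,\qquad\sum_{e\text{ finished}}\rho_e\lesssim\sqrt N .
\end{equation}

Next we count the keys set aside. In the grouping, a class loses at most $\min(p,Q)\le\sqrt{Qp}$ keys. By Markov's inequality, the number of keys set aside later in round $g$ has conditional mean at most $Q\Theta_g+\rho_*^{-\kappa}Q(\Omega_g+H_g)$. Hoeffding's inequality and \eqref{sums} give, with overwhelming probability,
\begin{equation}\label{aside}
\#\{\text{keys set aside}\}\lesssim\sqrt N .
\end{equation}

For a finished key $e$, let $U_e$ be its value and $D_e=D(R_e)$ its deadline. We claim that, with overwhelming probability,
\begin{equation}\label{disc}
\Delta:=\sup_{x,\tau}\big|\#\{e\text{ finished}:U_e\le x,\ D_e\le\tau\}-x(\tau-N)\big|\lesssim\sqrt N,
\end{equation}
where $x\in[0,1]$ and $\tau\in[N,2N]$. By monotonicity and a union bound, it suffices to treat fixed $x\in N^{-1}\mathbb Z$ and $\tau\in\mathbb Z$.

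Let $V(\sigma)$ be the conditional probability, in the refinement process, of the event in Proposition \ref{prop} iii) given the history $\sigma$. Consider $\sum_eV(\sigma_e)$ over the keys not set aside. Initially it equals $x(\tau-N)+O(1)$. Now $V$ is a martingale of the refinement process with values in $[0,1]$. With overwhelming probability, round $g$ therefore changes the sum by at most $Q\Theta_g+Q\sqrt N\log N$ plus the number of keys set aside. The total change is $\lesssim\sqrt N$.

At the end, $V(\sigma_e)=\mathbf 1_{\{D_e\le\tau\}}|R_e\cap[0,x]|/|R_e|$. By \textbf{I}, this is within $2\rho_e$ of the conditional probability that $U_e\le x$ and $D_e\le\tau$. Now \eqref{sums} and one more application of Hoeffding's inequality prove \eqref{disc}.

\subsubsection{Inserting the keys}
We use a randomized binary search with the following property. If a key has $p\le2^k(1+y)$ possible positions, where $k\ge0$ is an integer and $y\ge0$, then its expected cost is at most $k+4y$, whatever its true position.

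For $p\le2^k$ or $p>2^{k+1}$, ordinary binary search suffices. Otherwise let $p'=2(p-2^k)\le p$. Choose uniformly one of $\lfloor p/p'\rfloor$ disjoint runs of $p'$ consecutive positions, and join the positions of this run in adjacent pairs. Then $k$ comparisons determine a position or a pair. A further comparison is needed with probability at most $2p'/p\le4y$.

Insert the finished keys in increasing order of their deadlines, searching within $\hat R_e$ and using $k=k_e:=\lg(D_e|R_e|)$. Afterwards insert the keys set aside by ordinary binary search. The algorithm always sorts correctly, and it never makes more than $O(N\log^3N)$ comparisons.

By \eqref{dkw}, the interval $\hat R_e$ contains $N|\hat R_e|+O(N\delta)$ old keys. By \eqref{disc}, it contains at most $(D_e-N)|\hat R_e|+2\Delta$ new keys inserted before $e$. Since $|\hat R_e|\le|R_e|+2d_e$ and $d_e\ge\delta$, the number of positions for $e$ is at most
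\[
D_e|R_e|+C(Nd_e+\Delta)\le2^{k_e}(1+y_e),\qquad y_e=C\rho_e\big(1+\Delta/\sqrt N\big).
\]
By \eqref{sums} and \eqref{disc}, $\sum_ey_e\lesssim\sqrt N$. Given the keys and the preparation, the search costs are independent and each takes at most two consecutive values. So, with overwhelming probability, their sum exceeds $\sum_ek_e$ by an amount $\lesssim\sqrt N$.

It remains to count the comparisons of the preparation. By \eqref{depth}, the cost of a completed pattern can be divided among the members of the group, the $i$th paying $\lg(1/|J_i|)$. Since $Z\le0$, a finished key pays at most $\lg(1/|R_e|)$ in total. By \eqref{aside}, all comparisons charged to keys set aside, including interrupted patterns and their final insertion, amount to $\lesssim\sqrt N$.

Up to an excess $\lesssim\sqrt N$, the total cost is therefore at most
\[
\sum_{e\text{ finished}}\Big(\lg\frac1{|R_e|}+k_e\Big)=\sum_{e\text{ finished}}\lg D_e\le\int_N^{2N}\lg\tau\,d\tau+O(\Delta\log N).
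\]
The last step is an integration by parts using \eqref{disc} with $x=1$. The integral is at most $\lg((2N)!/N!)$. This proves Theorem \ref{thm:double}. \qed

\subsubsection{Proof of Theorem \ref{thm:main}}
Shuffle the input uniformly at random. The outcomes of comparisons are then distributed as in the i.i.d.\ model. To sort $n'$ keys, sort the first $N=\lfloor n'/2\rfloor$ of them recursively and apply Theorem \ref{thm:double}. If $n'$ is odd, insert the last key with $\lceil\lg n'\rceil$ comparisons. Once $n'\le\sqrt n$, use binary insertion, which costs at most $\lg n'!+n'$.

The factorials telescope, and the error terms form a geometric series. There are $O(\log n)$ applications of Theorem \ref{thm:double}, each with $N\ge\lfloor\sqrt n/2\rfloor$. Hence the cost is at most $\lg n!+O(n^{1/2+\eps})$ with overwhelming probability. As the cost is always $O(n\log^3n)$, the same bound holds in expectation.

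By Fubini's theorem, the random choices of the algorithm can be fixed so that its average cost over all input orders is at most this expectation. This gives a comparison tree and proves the bound on $A(n)$. \qed

\end{document}
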